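\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=0.9in]{geometry}
\usepackage[hidelinks]{hyperref}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}

\title{Poisson--Dirichlet law for the macroscopic loops\\ in the Bose gas, Spin O(N) and related models}
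\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the interacting random walk loop soup of Quitmann and Taggi on tori of dimension $d\ge3$. We prove that the normalised lengths of the long loops converge to the Poisson--Dirichlet distribution with parameter $N/2$, that mesoscopic loops carry no mass, and that the longest loop visits any two given vertices with probability close to one. This holds in the whole class of interactions for which Quitmann and Taggi found macroscopic loops, and also for $N=1$. It holds for every real $N>0$ in the loop representation of the Spin O(N) model, and in the weakly coupled discrete Bose gas with any repulsive potential of finite range, at any fugacity above the critical value of the free gas. In the latter cases the proof does not use reflection positivity.
\end{abstract}

\section{Introduction and main results}
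Quitmann and Taggi \cite{QT} introduced a system of interacting random walk loops with a loop weight $N$ and a fugacity $\lambda$. For $d\ge3$, integer $N\ge2$, reflection positive interactions and large $\lambda$, they proved that the expected length of a loop through a given vertex is of the order of the volume. Much more is expected to be true. Goldschmidt, Ueltschi and Windridge \cite{GUW} conjectured that in dimension three and higher the lengths of macroscopic loops follow a Poisson--Dirichlet law, see also \cite{NCSOS}. Benassi and Ueltschi \cite{BU} formulated this conjecture for the present loop soup with on-site interactions, and predicted the parameter $N/2$. In this paper we prove that the normalised lengths have this limit law. We also obtain macroscopic loops in regimes where neither a spin representation nor reflection positivity is available. We first describe what was known in the main examples.

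\paragraph{Spin O(N) model.}
For a suitable weight function the loop soup is the representation of the Spin O(N) model due to Brydges, Fr\"ohlich and Spencer \cite{BFS}. It makes sense for all real $N>0$, and for $N=1$ it is the random current model with uniform pairings at the vertices. The result of \cite{QT} needs at least two spin components. For $N=2$ it was shown in \cite{BU} that the probability that distant points form an even partition agrees with its Poisson--Dirichlet value. We obtain macroscopic loops, and their full joint law, for every $N>0$.

\paragraph{Interacting Bose gas.}
For $N=2$ the loop soup is a Bose gas in discrete space and time. The potentials in \cite{QT} must be separable, which excludes, for example, a nearest-neighbour repulsion. Finding a proof without reflection positivity is posed as a problem in \cite{FQQT}. Poisson--Dirichlet laws were known in mean field \cite{Schramm} and for annealed spatial permutations, where the loops do not interact through their positions \cite{BetzU,EP}. A recent preprint \cite{OAIbec} proves condensation in the dilute hard-sphere gas in the continuum; its conclusion concerns the condensate fraction.

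\paragraph{Lattice permutations and quantum spin systems.}
After \cite{QT}, reflection positivity gave macroscopic loops in the double dimer model \cite{QT2} and in dimer and permutation models with long-range weights \cite{KTW}. These results are lower bounds on expected lengths and on connection probabilities. For the quantum Heisenberg ferromagnet, spontaneous magnetisation and the limit law of the magnetisation are obtained in the preprints \cite{OAIferro,OAIsphere}. We use none of these results.

\subsection{Definitions}
We follow \cite{QT}. Let $\T_L=(\Z/L\Z)^d$, with origin $o$ and volume $V=L^d$. A rooted oriented loop is a nearest-neighbour path $\ell=(\ell(0),\dots,\ell(k))$ with $\ell(k)=\ell(0)$ and length $|\ell|=k\ge2$. A configuration is a finite ordered list of such loops, and its \emph{local time} $n_x$ is the total number of steps ending at $x$. Fix $N,\lambda>0$, a \emph{weight function} $U:\N_0\to[0,\infty)$ and an even \emph{potential} $v:\Z^d\to\R$. Put
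\[
v_L(x,y)=\sum_{z\in\Z^d}v(y-x+Lz),\qquad \Vcal(n)=\sum_{x,y\in\T_L}v_L(x,y)n_xn_y,\qquad \theta=\frac N2 .
\]
The \emph{random walk loop soup} (RWLS) is the probability measure
\begin{equation}\label{eq:rwls}
\mathcal P_L(\ell_1,\dots,\ell_k)\ \propto\ \frac{\theta^k}{k!}\prod_{i=1}^k\frac{\lambda^{|\ell_i|}}{|\ell_i|}\prod_{x\in\T_L}U(n_x)\,e^{-\Vcal(n)} .
\end{equation}

The potential is \emph{tempered} if it is summable and $\bar v:=v(o)+\sum_x\min(v(x),0)\ge0$. The weight function is \emph{good} if $\bar U(n)=U(n)e^{-\bar vn^2}$ satisfies $n\bar U(n+1)\le C\bar U(n)$ for some $C$ and all $n$. Its \emph{range} is $\sup\{n:U(n)>0\}$. The potential is \emph{separable} if, for even $L$ and each reflection $\Theta$ of $\T_L$ in a plane bisecting edges, the matrix $(-v_L(x,\Theta y))$, with $x,y$ in one half of the torus, is positive semidefinite. This is the form in which \cite[Definition 4.1]{QT} is used there.

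The Poisson--Dirichlet law $\PD(\theta)$ is the law of the decreasing rearrangement $(Z_1,Z_2,\dots)$ of the sequence $Y_i\prod_{j<i}(1-Y_j)$, where the $Y_i$ are independent Beta$(1,\theta)$ variables.

\subsection{Main result about the distribution of macroscopic loops}
Let $\ell^{(1)},\ell^{(2)},\dots$ be the loops in order of decreasing length, with ties broken at random. Fix any sequence $t_L\to\infty$ with $t_L=o(L^d)$. Let $\Lambda_L$ be the total length of the loops which are longer than $t_L$.

\begin{theorem}\label{thm:main}
Let $d\ge3$, let $N>0$ be real and let $\varepsilon\in(0,1)$. Assume one of the following.
\begin{enumerate}[(a)]
\item $N\in\{1,2,\dots\}$, $v$ is tempered and separable, $U$ is good with range at least $R_0(d,N,\varepsilon)$, $\lambda>\lambda_0(d,N,\varepsilon,U,v)$, and $L$ is even.
\item \emph{(Spin O(N) model.)} $v=0$, $U(n)=\Gamma(\frac N2)/(2^n\Gamma(\frac N2+n))$ and $\lambda>\lambda_0(d,N,\varepsilon)$.
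\item \emph{(Bose gas.)} $U\equiv1$, $\lambda>\frac1{2d}$ and $v=\gamma u$, where $u\ge0$ is even and finitely supported, $u(o)>0$, and $0<\gamma<\gamma_0(d,N,\varepsilon,\lambda,u)$.
\item \emph{(Bounded local time.)} $v=0$, $\lambda>\frac1{2d}$ and $U(n)=\one_{\{n\le R\}}$ with $R\ge R_0(d,N,\varepsilon,\lambda)$.
\end{enumerate}
Here $R_0,\lambda_0,\gamma_0$ are suitable positive and finite constants. Then, as $L\to\infty$:
\begin{enumerate}[(i)]
\item $\mathcal P_L(\Lambda_L\ge L^d)\to1$;
\item the finite-dimensional distributions of $\big(|\ell^{(i)}|/\Lambda_L\big)_{i\ge1}$ converge to those of $\PD(N/2)$;
\item $\displaystyle\liminf_{L\to\infty}\ \min_{x,y\in\T_L}\mathcal P_L\big(\ell^{(1)}\text{ visits $x$ and $y$}\big)\ge1-\varepsilon$.
\end{enumerate}
\end{theorem}

Case (a) with $N\ge2$ is the setting of \cite[Theorem 1.1]{QT}. That theorem bounds from below the expected length of a loop, and the connection probability of $o$ and $x$ when $x$ has odd coordinates and lies within a small multiple of $L$ from $o$. Since $\sum_iZ_i=1$ and $t_L$ is arbitrary, (ii) includes the statement that mesoscopic loops carry no mass.

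The value $\frac1{2d}$ in (c) and (d) is optimal. Indeed, in these cases deleting a loop cannot decrease the interaction factor in \eqref{eq:rwls}. Hence the expected number of loops of length $k$ through $o$ is at most $\theta(2d\lambda)^k$; see \cite{FQQT} for finer bounds.

Three questions remain open. We do not prove that $\Lambda_L/L^d$ has a deterministic limit, which is also part of the conjecture in \cite{BU}. We do not treat non-integer $N$ in the whole class (a). Finally, as in \cite{QT}, the range of $U$ must be large, so lattice permutations are not covered.

\paragraph{Paper organisation and proof structure.}
In Section \ref{sec:links} we view the loops as the cycles of a permutation of links, and state a general theorem which only asks that most edges carry many links. In Section \ref{sec:escape} we cut the cycles at some links and show that the exit law of a path is exactly a harmonic measure. This is a form of the BEST theorem \cite{BEST}, which was applied to local times and Markovian loops in \cite{Ding,LeJan}. It yields an estimate that is valid when the rest of the configuration conducts well, in the spirit of the protected Ward identities of \cite{DSZ}. To our knowledge, sparse sets of pinned points in a loop representation are also used in \cite{OAIferro}.

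Section \ref{sec:boxes} contains a deterministic multiscale analysis. Bad regions are encoded by binary trees, as in \cite{Sznitman,Rath}. In Section \ref{sec:spread} we prove that every union of cycles of sufficient density is present almost everywhere in the torus. In Section \ref{sec:macro} we deduce that there are macroscopic loops and no mesoscopic ones. In Section \ref{sec:pd} we prove that the number of contacts between two long arcs is proportional to the product of their lengths. This is the hypothesis of the split-merge heuristic of \cite{GUW,BU}, and we derive the limit law from it. In Section \ref{sec:proof} we check the assumption of the general theorem in cases (a)--(d).

\section*{Notation}
\begin{center}
\begin{tabular}{ll}
$E$, $e^-$, $e^+$ & set of links, tail and head of a link\\
$\pi$, $\cyc(\pi)$ & routing of the links and its number of cycles\\
$\sigma_T$ & permutation induced by $\pi$ on $T\subset E$\\
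$\nu(X)$, $\phi(X)$ & density of links and of marked links in $X$\\
$l_k$, $h$, $w$ & scale ratios, number of scales, and $2^{h-3}$\\
$\LL$, $\LL_r$ & links on cycles of length $>t_L$, respectively $\ge rV$\\
$\omega$ & contact measure on $E\times E$
\end{tabular}
\end{center}
Constants $c,C,C_l$ never depend on $L$ and may change from line to line. We write w.h.p.\ for ``with probability tending to one as $L\to\infty$''. Lengths such as $rV$ are rounded to integers without comment.

\section{Random link model}\label{sec:links}
A \emph{network} is a finite set $E$ of labelled oriented links on the edges of $\T_L$, such that the same number $n_x$ of links enters and leaves each vertex $x$. A \emph{routing} is a permutation $\pi$ of $E$ with $(\pi e)^-=e^+$ for all $e$. In the \emph{random link model} $\P$ the network is random and, given the network, $\pi$ has probability proportional to $\theta^{\cyc(\pi)}$. The next lemma is a variant of the equivalence in \cite[Section 3]{QT}.

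\begin{lemma}\label{lem:equiv}
Give a network with $m_{xy}$ links from $x$ to $y$, together with a routing $\pi$, the weight
\[
\theta^{\cyc(\pi)}\prod_{(x,y)}\frac{\lambda^{m_{xy}}}{m_{xy}!}\prod_xU(n_x)\,e^{-\Vcal(n)} .
\]
Then the cycles of $\pi$ are distributed as the loops of the RWLS, up to roots and order. The numbers $m_{\{x,y\}}=m_{xy}+m_{yx}$ have weight
\begin{equation}\label{eq:mu}
\mu(m)=Z(m)\prod_{f\text{ edge}}\frac{\lambda^{m_f}}{m_f!}\prod_xU(n_x)\,e^{-\Vcal(n)},
\end{equation}
where $Z(m)$ is the sum of $N^{\#\mathrm{loops}}$ over all ways of pairing the unoriented links at each vertex.
\end{lemma}
\begin{proof}
The steps of a list of rooted loops can be labelled by links in $\prod m_{xy}!$ ways. A routing with cycles $\ell_1,\dots,\ell_k$ comes from $k!\prod|\ell_i|$ labelled lists. This proves the first claim. For the second, the links on $\{x,y\}$ can be given directions in $\binom{m_{\{x,y\}}}{m_{xy}}$ ways, and every loop of labelled links has two orientations.
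\end{proof}

Fix an integer $M$. An edge is \emph{thick} if it carries at least $2M$ links. A vertex is \emph{thin} if one of its edges is not thick.

\begin{definition}
A sequence of random networks on $\T_L$, $L\to\infty$, is \emph{$M$-dense} if their laws are translation invariant, the variables $n_o$ are uniformly integrable, and
\begin{equation}\label{eq:dense}
\P(\text{all vertices of $Y$ are thin})\le M^{-|Y|}\qquad\text{for all }Y\subset\T_L .
\end{equation}
\end{definition}

\begin{theorem}\label{thm:general}
For $d\ge3$, $\theta>0$ and $\varepsilon\in(0,1)$ there is $M$ such that statements (i)--(iii) of Theorem \ref{thm:main}, with $N=2\theta$, hold for the cycles of every $M$-dense random link model.
\end{theorem}

For example, the theorem applies to the deterministic network with $M$ links in each direction on every edge.

On each thick edge we \emph{mark} $M$ links having the same direction, by a rule that depends only on the network. For $X\subset E$ put
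\[
\nu(X)=\frac{|X|}V,\qquad \phi(X)=\frac{\#\{\text{marked links in }X\}}{dMV}\le\min(1,\nu(X)).
\]
Let $\partial X$ be the set of links $e$ such that exactly one of $e$ and $\pi e$ lies in $X$. An \emph{arc} is a set of consecutive links of a cycle, possibly the whole cycle.

For $t\in T\subset E$, let $\sigma_Tt$ be the first of $\pi t,\pi^2t,\dots$ which lies in $T$. The arc \emph{issued from} $t$ is $\{\pi t,\dots,\sigma_Tt\}$. If $\tau$ is a permutation of $T$ which preserves heads, then $\pi\tau$ is again a routing. It has the same cycles avoiding $T$, and the same arcs, issued from permuted links. Its induced permutation is $\sigma_T\tau$, so that
\begin{equation}\label{eq:reroute}
\P(\pi\tau)/\P(\pi)=\theta^{\cyc(\sigma_T\tau)-\cyc(\sigma_T)} .
\end{equation}

\section{Derivation of the escape estimate}\label{sec:escape}
In this section the network and a set $T\subset E$ are fixed. Let $\Q_T$ be the law on routings in which each cycle avoiding $T$ has weight $\theta$ and all other cycles have weight one.

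An \emph{exploration} reveals all cycles avoiding $T$, and then initial pieces of some of the arcs issued from $T$, possibly adaptively. The unrevealed links outside $T$ are \emph{inner}; let $I$ be their set. The last revealed link of an unfinished arc is a \emph{source}. If nothing of the arc issued from $t$ has been revealed, its source is $t$. The links of $T$ which have not been reached are \emph{sinks}. Given the exploration, the rest of $\pi$ is, under $\Q_T$, uniform among the incidence-preserving bijections
\[
I\cup\{\text{sources}\}\to I\cup\{\text{sinks}\}
\]
which have no cycle in $I$.

The \emph{residual walk} leaves each vertex along a uniformly chosen outgoing inner link or sink, and stops when it takes a sink. For $g:\T_L\to\R$ and $X\subset E$ write $\Ecal_X(g)=\sum_{e\in X}(g(e^+)-g(e^-))^2$.

\begin{lemma}[Harmonic measure]\label{lem:harm}
Let $J$ be a set of sinks. Let $g(x)$ be the probability that the residual walk from $x$ stops in $J$, with $g(x)=0$ if no inner link or sink leaves $x$. Given the exploration, the $\Q_T$-probability that the arc with source $s$ ends in $J$ equals $g(s^+)$. Moreover,
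\begin{equation}\label{eq:harm}
\sum_{s\text{ source}}g(s^+)=|J|,\qquad \Ecal_I(g)\le|J| .
\end{equation}
\end{lemma}
\begin{proof}
Let $\Pi$ be the matrix of a uniform incidence-preserving bijection, with no condition on cycles. It consists of independent uniform permutation matrices, one for each vertex. Its mean $\bar\Pi$ is the transition matrix of the residual walk on links.

The expectation of each minor of $\Pi$ is the same minor of $\bar\Pi$. Indeed, a minor either vanishes identically or factorises over the vertices. A factor of size one has the correct mean. A factor of larger size has mean zero, as we see by exchanging two rows, and it vanishes for $\bar\Pi$, whose blocks have rank one.

For a source $s$ and a sink $t$, consider
\[
\det(\mathrm{Id}-\Pi_{II})\qquad\text{and}\qquad
\det\begin{pmatrix}\mathrm{Id}-\Pi_{II}&-\Pi_{It}\\ \Pi_{sI}&\Pi_{st}\end{pmatrix}.
\]
If there is a cycle in $I$, its rows sum to zero and both determinants vanish. Otherwise $\Pi_{II}$ is nilpotent and the first determinant is one. The second is then $\Pi_{st}+\Pi_{sI}(\mathrm{Id}-\Pi_{II})^{-1}\Pi_{It}$, the indicator that the path from $s$ ends at $t$. Both determinants are linear combinations of minors of $\Pi$. Hence the ratio of their expectations is $\bar\Pi_{st}+\bar\Pi_{sI}(\mathrm{Id}-\bar\Pi_{II})^{-1}\bar\Pi_{It}$. This is the first claim.

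Put $\tilde g(e)=g(e^+)$ on inner links and $\tilde g=\one_J$ on sinks. Then $g(x)$ is the mean of $\tilde g$ over the inner links and sinks leaving $x$. Their number equals the number of inner links and sources entering $x$. Summing over $x$ gives the first identity in \eqref{eq:harm}. Summing the variances instead gives
\[
\sum_{e\in I\cup\{\text{sinks}\}}\big(\tilde g(e)-g(e^-)\big)^2=|J|-\sum_{s\text{ source}}g(s^+)^2\le|J|.\qedhere
\]
\end{proof}

Now let $T$ be the disjoint union of $A$, $B$ and $T_0$, and let $q_1,\dots,q_{|B|}>0$. We call $X\subset E$ \emph{protective} if the following holds. Whenever $\emptyset\ne B'\subset B$ and $g:\T_L\to[0,1]$ satisfy
\begin{equation}\label{eq:protect}
\sum_{t\in A\cup B'}g(t^+)\le|B'|+|T_0|\qquad\text{and}\qquad\Ecal_X(g)\le2|T|,
\end{equation}
we have $\min_{t\in B'}g(t^+)\le q_{|B'|}$. Let $\mathcal B$ be the event that no arc issued from $B$ ends in $A$, and that the union of the arcs issued from $T\setminus B$ is protective.

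\begin{proposition}[Escape estimate]\label{prop:escape}
Partition each of $A,B,T_0$ into \emph{blocks} $D$, such that the links of a block have the same head. With $c_\theta=\max(\theta-1,\log\frac1\theta)$,
\[
\P(\mathcal B)\le\prod_D(e|D|)^{c_\theta}\prod_{j=1}^{|B|}q_j .
\]
\end{proposition}
\begin{proof}
Under $\Q_T$, reveal the cycles avoiding $T$, and then the arcs issued from $B$, one whole arc at a time. Suppose that the arcs from a set $B'$ of size $j$ remain, and that no revealed arc has ended in $A$. Let $J$ be the set of sinks outside $A$, so that $|J|=j+|T_0|$. The arcs issued from $T\setminus B$ lie in $I\cup T$. By \eqref{eq:harm}, the function $g$ of Lemma \ref{lem:harm} satisfies \eqref{eq:protect} for their union. So $\mathcal B$ is impossible unless some $t\in B'$ has $g(t^+)\le q_j$. We reveal the arc from this $t$ next. It ends outside $A$ with probability at most $q_j$. Hence $\Q_T(\mathcal B)\le\prod_jq_j$.

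Next, $\P(\mathcal B)=\Q_T(\theta^{\cyc(\sigma_T)}\one_{\mathcal B})/\Q_T(\theta^{\cyc(\sigma_T)})$. Both $\Q_T$ and $\mathcal B$ are invariant under $\pi\mapsto\pi\tau$ when $\tau$ preserves each block. In both expectations we may therefore replace $\theta^{\cyc(\sigma_T)}$ by the mean of $\theta^{\cyc(\sigma_T\tau)}$ over such $\tau$. Choose the values of $\tau$ one by one. When $j$ values remain in the current block, at most one of them closes a cycle of $\sigma_T\tau$. So $\cyc(\sigma_T\tau)$ is dominated by a sum of independent Bernoulli variables with total mean at most $\Sigma=\sum_D\log(e|D|)$. The mean of $\theta^{\cyc(\sigma_T\tau)}$ thus lies in $[1,e^{(\theta-1)\Sigma}]$ if $\theta\ge1$, and in $[\theta^\Sigma,1]$ if $\theta<1$.
\end{proof}

\section{Good boxes and their properties}\label{sec:boxes}
This section is deterministic. Fix an integer $l$, large in terms of $d$, and put $l_k=2^kl$. The intervals of level $0$ are the points of $\Z/L\Z$. Suppose that there are $N_k$ intervals of level $k$. If $N_k\ge l_kl_{k+1}$, we group them into $\lfloor N_k/l_k\rfloor$ runs of $l_k$ or $l_k+1$ consecutive intervals, and these runs are the intervals of level $k+1$. Otherwise we merge all of them and stop, putting $h=k+1$. Then $h\to\infty$ and $\log L=O(h^2)$. We put $w=2^{h-3}$.

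A \emph{$k$-box} is a product of intervals of level $k$. The $k$-boxes in a $(k+1)$-box are its \emph{children}. They form a rectangular array whose sides lie between $l_k$ and $l_{k+1}^2$. Two boxes of the same level are \emph{adjacent} if they share a face. Since $d\ge3$, the array of children stays connected after the removal of any two of them. The volumes of two $k$-boxes differ by a factor of at most $\prod_j(1+1/l_j)^d\le2$.

We write $Q_k(x)$ for the $k$-box containing $x$. We write $Q^+$ for the union of the $3^d$ boxes of the same level around and including $Q$, with $\T_L^+=\T_L$.

A set of vertices is \emph{sparse} if it has at most $4^k$ points in every $k$-box, for all $k$. It is \emph{lean} if it meets at most $2^{h-k+2}$ boxes of level $k$, for all $k$. Choosing these boxes level by level from the top, we get
\begin{equation}\label{eq:lean}
\#\{\text{lean sets}\}\le2\prod_{k<h}\big(e\,l_{k+1}^{2d}\big)^{2^{h-k+2}}\le C_l^{\,w}.
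\end{equation}

Suppose that some edges are declared \emph{good}. A vertex is good if all its edges are good. A box of positive level is good if at most two of its children are bad, that is, not good. The \emph{core} of a good $k$-box $Q$ is the set of $x\in Q$ such that $Q_0(x),\dots,Q_k(x)$ are all good. It misses a proportion of at most $\sum_j4l_j^{-d}\le1/(2l)$ of $Q$. A bad child $Q^*$ of a box is \emph{accessible} from a good child $Q'$ if they are joined by a path of adjacent children, all of which are good except $Q^*$. For $g:\T_L\to\R$ put
\[
\Dcal(g;Y)=\sum_{x\in Y}\ \sum_{y:\,\{x,y\}\text{ good}}(g(x)-g(y))^2,\qquad \Dcal(g)=\Dcal(g;\T_L).
\]
For a good box $Q$ let $g_Q$ be the mean of $g_P$ over its good children $P$, starting from $g_{\{x\}}=g(x)$.

\begin{lemma}\label{lem:trace}
For each $g$ there is $\Psi:\T_L\to[0,\infty)$ such that $\sum_{y\in Y}\Psi(y)\le C_l\Dcal(g)$ for all sparse $Y$, and the following hold.
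\begin{enumerate}[(i)]
\item If $y$ is in the core of $Q$, and $y'$ is $y$ or a neighbour of $y$, then $(g(y')-g_Q)^2\le\Psi(y)$.
\item If the $k$-box $Q^*$ is accessible from $Q'$, then $Q^*$ contains bad vertices $y_1,\dots,y_{2^k}$, not depending on $g$, with $(g(y_i)-g_{Q'})^2\le\Psi(y_i)$. The vertices $y_i$ and $y_j$ lie in the same $r$-box if and only if $\lceil i/2^r\rceil=\lceil j/2^r\rceil$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that adjacent good $k$-boxes satisfy
\begin{equation}\label{eq:adjacent}
(g_Q-g_{Q'})^2\le\rho_k\Dcal(g;Q\cup Q'),\qquad\rho_0=1,\quad\rho_{k+1}=C\rho_kl_k^{2-d},
\end{equation}
with $C=C(d)$. The case $k=0$ is clear. Let $Q,Q'$ have level $k+1<h$. Let $\Sigma$ be the sum of $(g_P-g_{P'})^2$ over adjacent good $k$-boxes in $Q\cup Q'$. By induction $\Sigma\le2d\rho_k\Dcal(g;Q\cup Q')$. These good $k$-boxes form a connected set, so any two values $g_P$ differ by at most $C(l_k^d\Sigma)^{1/2}$.

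Consider the rows of $k$-boxes perpendicular to the common face. All but four of them are entirely good. By the Cauchy--Schwarz inequality, the means of $g_P$ over these rows in $Q$ and in $Q'$ differ by at most $Cl_k^{1-d}(l_k^d\Sigma)^{1/2}$. The other rows hold a proportion of at most $Cl_k^{1-d}$ of the children. So the two means differ from $g_Q$ and $g_{Q'}$ by a quantity of the same order. This proves \eqref{eq:adjacent}.

Since $d\ge3$, $\rho_k$ decays faster than any exponential. Hence, if good $k$-boxes $P,P'$ are joined by a path of good $k$-boxes in $Q^+$, where $Q$ has level $k+1$, then
\begin{equation}\label{eq:path}
(g_P-g_{P'})^2\le Cl_{k+1}^{2d}\rho_k\Dcal(g;Q^+)\le C_l16^{-k}\Dcal(g;Q^+).
\end{equation}
Put $\Psi(y)=C_l\sum_{k=0}^h8^{-k}\Dcal(g;Q_k(y)^+)$, with a large constant. The bound for sparse sets is immediate. For (i), write $g(y)-g_Q$ as a telescoping sum along the boxes $Q_k(y)$. Then use \eqref{eq:path} and the inequality $(\sum_ka_k)^2\le\sum_k2^{k+1}a_k^2$.

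For (ii), call $(Q,P)$ a \emph{pair} if $Q$ is bad, $P$ is good, and they are adjacent. Consider a pair of level $r+1$. Let $\mathcal C$ be the connected component of good $r$-boxes in $Q\cup P$ which contains the good children of $P$. We claim that at least two bad children of $Q$ are adjacent to $\mathcal C$. Otherwise, remove the one such child, if there is one. The other children of $Q$ are connected, and one of them is adjacent to a good child of $P$. So all of them belong to $\mathcal C$, and $Q$ is good, a contradiction.

We thus obtain two pairs $(Q_i,P_i)$ of level $r$, where $Q_1,Q_2$ are distinct children of $Q$ and $P_i\in\mathcal C$. By \eqref{eq:path}, $(g_{P_i}-g_P)^2\le C_l16^{-r}\Dcal(g;Q^+)$. Start from the pair formed by $Q^*$ and its predecessor on the path from $Q'$, and iterate down to level zero. In a pair of level zero the edge between the two vertices is good. Telescoping as before proves (ii).
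\end{proof}

Suppose that $\T_L$ is good. A box is \emph{safe} if it is good and so are all boxes containing it. A box $Q$ is \emph{sheltered} if the $3^d$ boxes forming $Q^+$ are safe. The $k$-boxes which are not sheltered cover a proportion of at most $2\cdot3^d\sum_{j\ge k}4l_j^{-d}\le2^{-k}$ of the torus.

\begin{lemma}\label{lem:cross}
Let $Q$ be a sheltered $k$-box, $1\le k<h$. A nearest-neighbour path from $Q$ to the complement of $Q^+$ visits, before it leaves $Q^+$, a sparse set of $2^k$ vertices of the core of $\T_L$.
\end{lemma}
\begin{proof}
The path crosses $l_{k-1}$ concentric layers of $(k-1)$-boxes around $Q$. Group them into consecutive triples. At most $2\cdot3^d$ of the $(k-1)$-boxes in $Q^+$ are not safe. So at least $\lfloor l_{k-1}/3\rfloor-2\cdot3^d\ge2^k$ triples are entirely safe. In each such triple, the first box $P$ visited in the middle layer is sheltered. By induction, or trivially if $k=1$, the path visits a core vertex in $P^+$. We obtain $2^k$ core vertices in distinct $(k-1)$-boxes, and such a set is sparse.
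\end{proof}

\section{Spreading of the loops}\label{sec:spread}
Given $X\subset E$ and $\alpha>0$, declare an edge good if it is thick and at least $\alpha M$ of its marked links lie in $X$. We say that $X$ is \emph{$\alpha$-spread} if $\T_L$ is then a good box. In that case we call the core of $\T_L$ the core of $X$. With these good edges,
\begin{equation}\label{eq:energy}
\Dcal(g)\le\frac2{\alpha M}\,\Ecal_X(g).
\end{equation}
The goal of this section is the following proposition.

\begin{proposition}\label{prop:spread}
For every $\beta\in(0,1)$ there is $\alpha=\alpha(\beta,\theta)>0$ with the following property. Let $l$ be large enough, and then $M$ large enough. In every $M$-dense random link model, w.h.p., $\phi(E)\ge1-\beta$, and every $X\subset E$ with $\phi(X)\ge\beta$ and $|\partial X|\le h$ is $\alpha$-spread.
\end{proposition}

Put $\delta=1/l$. By \eqref{eq:dense} and \eqref{eq:lean}, if $M$ is large then w.h.p.\ no lean set contains $w$ thin vertices. Also $|E|\le V^2$ w.h.p. We fix a network with these two properties. All bounds below are uniform in this choice.

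A \emph{witness} is a lean set of $w$ vertices together with, for each of them, a thick edge whose marked links point to it. There are at most $C_l^w$ witnesses. A bad vertex which is not thin has a thick edge which is not good. We choose one such edge, and call the vertex \emph{inward} or \emph{outward} according to the direction of its marked links. Reversing all links and inverting $\pi$ exchanges the two types and preserves our assumptions. At the cost of a factor two in probability, we may therefore assume below that the inward type is at least as frequent as the outward type.

\subsection{A spread union of cycles}
Choose two children of $\T_L$, two children of each of these, and so on. The chosen boxes, together with $\T_L$, are the \emph{nodes}. The nodes of level zero form a sparse set $S$ of $2^h$ vertices. At each $s\in S$ which is not thin, choose $K_1$ entering and $K_1$ leaving links. Let $A_0$ be the set of chosen links, so that $|A_0|\le16K_1w$. Let $H$ be the union of the cycles meeting $A_0$.

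\begin{lemma}\label{lem:H}
There is $K_1=K_1(d,\theta,l)$ such that, for large $M$, the set $H$ is $(1-\delta)$-spread w.h.p. In particular $\phi(H)\ge1-2\delta$ w.h.p.
\end{lemma}
\begin{proof}
Suppose that $\T_L$ is bad. We attach a bad vertex $y_s$ to each $s\in S$. If $s$ is bad, put $y_s=s$. Otherwise $s$ is in the core of a good node $Q'$ whose parent $Q$ is bad. The children of $Q$ cannot be disconnected by removing two of them, so at least three bad children are accessible from $Q'$. We choose one, $Q^*$, which is not a node, making different choices for different $Q'$. If the core of $Q'$ contains $c$ points of $S$, we attach to them the first $c$ vertices of $Q^*$ given by Lemma \ref{lem:trace}(ii).

The boxes $Q^*$ are disjoint from each other and from $S$, so the $y_s$ are distinct. Let $Y$ be their set. A node of level $k$ contains $y_s$ only if it contains $s$. Any other $k$-box which meets $Y$ lies inside a single $Q^*$. Hence each $k$-box contains at most $2^k$ points of $Y$, and $Y$ is sparse. It is also lean. Indeed, there are $2^{h-k}$ nodes of level $k$, there are fewer than $2^{h-k+1}$ boxes $Q^*$ of level at least $k$, and in each of these $Y$ meets $\lceil c/2^k\rceil$ boxes of level $k$. By Lemma \ref{lem:trace},
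\begin{equation}\label{eq:sy}
\sum_{s\in S}(g(s)-g(y_s))^2\le C_l\Dcal(g)\qquad\text{for all }g.
\end{equation}
Fewer than $w$ of the $8w$ points of $Y$ are thin, so $w$ inward points of $Y$ form a witness. If $y_s$ is not thin, then neither is $s$.

Fix the witness. Choose a uniform set of $K_0\le K_1$ marked links on each of its edges, independently of $\pi$. Let $B$ be their union and $b=K_0w$. For large $M$, the set $B$ avoids $H$ with probability at least $(\delta/2)^b$. We claim that in this case the event $\mathcal B$ occurs, with $A=A_0$, $T_0=\emptyset$, and
\[
q_j=3K_0/K_1\quad\text{for }j\ge b/2,\qquad q_j=1\quad\text{otherwise}.
\]
No arc from $B$ ends in $A_0$, and the arcs from $A_0$ make up $H$. Let $B'$ and $g$ satisfy \eqref{eq:protect} with $X=H$ and $|B'|\ge b/2$. At least $w/2$ points $y_s$ are heads of links of $B'$. By \eqref{eq:protect}, the mean of $g(s)$ over the corresponding $s$ is at most $2K_0/K_1$. By \eqref{eq:energy} and \eqref{eq:sy}, the mean of $|g(s)-g(y_s)|$ is at most $(C_lK_1/M)^{1/2}$. This is less than $K_0/K_1$ for large $M$, which proves the claim.

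The set $T$ splits into at most $(16d+9)w$ blocks of size at most $K_1$. We apply Proposition \ref{prop:escape}, average over $B$ and sum over the witnesses. This gives
\[
\P(H\text{ is not $(1-\delta)$-spread})\le2\Big[C_l\,(2/\delta)^{K_0}(eK_1)^{(16d+9)c_\theta}(3K_0/K_1)^{K_0/2}\Big]^w .
\]
Take $K_0>2(16d+9)c_\theta$, and then $K_1$ so large that the bracket is less than one.
\end{proof}

\subsection{Proof of Proposition \ref{prop:spread}}
Choose $\kappa$, the inverse of an integer, and then $\alpha\le1/4$, such that
\begin{equation}\label{eq:kappa}
(2/\beta)\,e^{c_\theta}\sqrt{2\kappa}\le e^{-2},\qquad1-2\alpha\ge e^{-\kappa}.
\end{equation}
Let $\delta\le\beta/6$. Let $K\ge68K_1/\kappa$ be a large multiple of $1/\kappa$, and put $b=Kw$ and $a=\kappa b$. By Lemma \ref{lem:H} we may assume that $H$ is $(1-\delta)$-spread. Then $\phi(E)\ge1-\beta$.

\emph{The first failure.} Suppose that some $X$ as in the statement is not $\alpha$-spread. Then neither is $X\cap H$. Starting from $H$, remove the links of $H\setminus X$ one at a time, following $\pi$ and finishing each maximal arc before beginning the next. Let $X'$ be the first set obtained which is not $\alpha$-spread. Then $|\partial X'|\le h+2$ and $\phi(X')\ge\beta-2\delta$. From now on ``good'' refers to $X'$ and $\alpha$.

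Removing one link affects only two vertices, so at most four children of $\T_L$ are bad. The cores of the other children cover a proportion of at least $1-\delta$ of the torus. Call a triple $(x,i,j)\in\T_L\times\{1,\dots,d\}\times\{1,\dots,M\}$ \emph{useful} if $x$ lies in one of these cores and the $j$-th marked link on $\{x,x+\boldsymbol e_i\}$ lies in $X'$. There is a good child $Q'$ of $\T_L$ such that, among the triples with $x\in Q'$, the useful ones have proportion at least $\beta-3\delta\ge\beta/2$.

Some bad child is accessible from $Q'$. Lemma \ref{lem:trace}(ii) gives a sparse and lean set of $4w$ bad vertices in it. More than $3w/2$ of them are inward. We discard those whose chosen edge carries a link of $\partial X'$, and form a witness from the others.

\emph{The test.} Fix the witness, the box $Q'$ and the set $\partial X'$. Since $h\log L=o(w)$, there are at most $C_l^we^{o(w)}$ choices. Independently of $\pi$, let $B$ consist of a uniform set of $K$ marked links on each edge of the witness. If $\alpha M\ge K$, then $B$ avoids $X'$ with probability at least $(1-2\alpha)^b\ge e^{-a}$.

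Let $A$ be the set of links given by $a$ independent uniform triples with $x\in Q'$. All these triples are useful with probability at least $(\beta/2)^a$. Given this, the probability that two of their vertices lie in the same $(h-2)$-box is at most $4a^2l_{h-2}^{-d}/\beta$, which tends to zero since $d\ge3$. Hence, with probability at least $\frac12(\beta/2)^a$, the triples are useful and their vertices are distinct and form a sparse set.

Suppose that both choices succeed, and put $T=A\cup B\cup A_0\cup\partial X'$. Then $|T_0|\le17K_1w\le a/4$. We claim that $\mathcal B$ occurs with
\[
q_j=1-\frac a{2(a+j)}\quad\text{for }j\ge a,\qquad q_j=1\quad\text{otherwise}.
\]
Since $\partial X'\subset T$ and $B$ avoids $X'\cup\partial X'$, the arcs issued from $B$ avoid $X'$. So they do not end in $A$. Since $X'\subset H$, the other arcs cover $X'$.

Let $B'$ and $g$ satisfy \eqref{eq:protect} for the set $X'$, with $j=|B'|\ge a$. By Lemma \ref{lem:trace}, \eqref{eq:energy} and the Cauchy--Schwarz inequality,
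\[
\sum_{t\in A\cup B}|g(t^+)-g_{Q'}|\le\big(2b\cdot C_lK\Dcal(g)\big)^{1/2}\le b\Big(\frac{C_lK}{\alpha M}\Big)^{1/2}\le\frac a{12}
\]
for large $M$. Therefore $(a+j)g_{Q'}\le j+a/3$, and
\[
\min_{t\in B'}g(t^+)\le\frac{j+a/3}{a+j}+\frac a{12j}\le q_j .
\]
This proves the claim.

\emph{Conclusion.} We have $\prod_jq_j\le\exp\big(-\frac a2\sum_{j=a}^b\frac1{a+j}\big)\le(2\kappa)^{a/2}$. Split $A$ into singletons, and $B$ and $T_0$ into a total of at most $(16d+10)w$ blocks of size at most $K$. By Proposition \ref{prop:escape} and \eqref{eq:kappa}, the probability of failure is at most
\[
e^{o(w)}C_l^w\,e^a(2/\beta)^a\,e^{c_\theta a}(eK)^{(16d+10)c_\theta w}(2\kappa)^{a/2}\le e^{o(w)}\Big[C_l(eK)^{(16d+10)c_\theta}e^{-\kappa K}\Big]^w .
\]
We choose $K$ such that the bracket is less than one, and finally we choose $M$.\qed

\section{Macroscopic and mesoscopic loops}\label{sec:macro}
We now fix the constants for Theorem \ref{thm:general}. Recall that $Z_1$ is the largest part under $\PD(\theta)$. Choose $\beta\le1/20$ with $P(Z_1\le2\beta)<\varepsilon/4$. Take $\alpha$ from Proposition \ref{prop:spread} and put $p=\frac12P(Z_1>1-\alpha/2)>0$. Then take $l\ge\max(4/p,4/\varepsilon)$ and $M$ as in that proposition, and consider an $M$-dense model.

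Translation invariance and uniform integrability imply that $\nu(E)$ is uniformly integrable, and that
\begin{equation}\label{eq:ui}
\lim_{\zeta\to0}\ \sup_L\ \E\max_{|Y|\le\zeta V}\nu(\{e:e^+\in Y\})=0 .
\end{equation}
Let $\LL$ be the union of the cycles longer than $t_L$, and $\LL_r$ the union of those of length at least $rV$.

\begin{lemma}\label{lem:macro}
We have $\lim_{r\to0}\limsup_{L\to\infty}\P(\phi(\LL_r)<3/4)=0$.
\end{lemma}
\begin{proof}
Let $F_k$ be the event that, after removing the $k$ cycles with the largest values of $\phi$, the remaining cycles have total $\phi$ at least $3\beta$. Let $G_x$ be the event that $\{x,x+\boldsymbol e_1\}$ is not thick, or that one cycle contains more than $(1-\alpha)M$ of its marked links.

Suppose that this edge is thick, and let $T$ be the set of its marked links. Condition on the class $\{\pi\tau:\tau\text{ permutes }T\}$. By \eqref{eq:reroute}, $\sigma_T$ then has the Ewens law, with weights $\theta^{\cyc}$. Its cycle partition is that of $M$ independent samples from a $\PD(\theta)$ partition \cite[Chapter 3]{Pitman}. By Markov's inequality, $G_x$ has conditional probability at least $p$. Within a class only the cycles meeting $T$ change, and there are at most $M$ of them. So if one member of the class is in $F_{k+M}$, then all members are in $F_k$. Therefore
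\[
\P(F_k\cap G_x)\ge p\,\P(F_{k+M}).
\]

Let $k\ge1/\beta$. On $F_k$ each remaining cycle has $\phi\le\beta$, so these cycles can be divided into two groups with $\phi\ge\beta$ each. W.h.p.\ both groups are $\alpha$-spread. The event $G_x$ fails when $x$ is in both cores. Averaging over $x$ gives $p\,\P(F_{k+M})\le\frac2l\P(F_k)+o(1)$. Since $2/l\le p/2$, it follows that $\lim_k\limsup_L\P(F_k)=0$. Outside $F_k$, w.h.p., $\phi(\LL_r)\ge1-4\beta-kr\ge4/5-kr$.
\end{proof}

\begin{lemma}\label{lem:meso}
We have $\lim_{r\to0}\limsup_{L\to\infty}\E\,\nu(\LL\setminus\LL_r)=0$.
\end{lemma}
\begin{proof}
Let $t_L\le t_L'=o(V)$. By a diagonal argument and uniform integrability, it suffices to show that the probability that a uniform link lies on a cycle with length in $(t_L,t_L']$ tends to zero.

Fix $k\ge2$. Given the network, let $z_1,\dots,z_k$ be independent uniform links, let $T$ be their set, and let $H$ be the union of their cycles. Let $\Q$ be the joint law in which $\pi$ is sampled from $\Q_T$. The density of $\Q$ with respect to $\P$ is bounded above and below in terms of $k$, so ``w.h.p.'' has the same meaning for both. W.h.p.\ the $z_i$ are distinct, and none is reached from another within $2t_L'$ steps.

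Choose uniform integers $u\in[t_L/2,t_L]$ and $u'\in[t_L',2t_L']$. The first exploration reveals the cycles avoiding $T$ and the first $u$ links of every arc. The second one reveals, in addition, the first $u'$ links of the arc from $z_1$. Let $G$ be the event that $\phi(H)\ge1/2$, and that after the first exploration the arc from $z_1$ and some other arc are unfinished. Define $G'\subset G$ in the same way for the second exploration. Let $j\ge2$ be the number of unfinished arcs; on $G'$ it is the same for both explorations.

\emph{Claim.} On $G$, the conditional $\Q$-probability of $\{\sigma_Tz_1=z_1\}$ given the first exploration differs from $1/j$ by a quantity which tends to zero in probability. The same holds on $G'$ for the second exploration.

The two proofs are identical. W.h.p.\ $z_1$ is a sink. Let $g$ be the function of Lemma \ref{lem:harm} for $J=\{z_1\}$. Put $s=1/(20k)$. By a rule depending only on $\pi$, cut $\LL_s$ into arcs, called cells, with lengths between $sV$ and $2sV$. Let $X$ be the union of the cells in $H$ which consist of inner links. At most $2k$ cells of $H$ are excluded, and at most $k$ cycles of $H$ lie outside $\LL_s$. Hence $\phi(X)\ge1/2-5ks\ge\beta$. The number of cells is tight, so w.h.p.\ $X$ is $\alpha$-spread. By \eqref{eq:harm} and \eqref{eq:energy}, $\Dcal(g)\le C$.

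Each source is one of the links $\pi^uz_i$ or $\pi^{u'}z_1$. Under $\P$ these links are uniform given $\pi$. Moreover $X$ belongs to a family of unions of cells which depends only on $\pi$ and has tight size. Fix a large level $i$. By \eqref{eq:ui}, the head of every source lies in an $i$-box sheltered for $X$, except with a probability which tends to zero as $L\to\infty$ and then $i\to\infty$.

W.h.p.\ no sink is within a given bounded distance of a source. For two different arcs this follows from independence. For a single arc it holds because $u$ and $u'$ are uniform on growing ranges, an unfinished arc does not repeat links, and the number of links near a uniform link is tight by \eqref{eq:ui}.

Let $x$ be the head of a source. By the maximum principle for the residual walk, there is a path from $x$ to the tail of a sink along which $g\ge g(x)$. There is another one along which $g\le g(x)$. Both leave $Q_i(x)^+$. By Lemmas \ref{lem:cross} and \ref{lem:trace}(i), each contains a vertex $y$ with $(g(y)-g_{\T_L})^2\le C2^{-i}$. Thus $|g(x)-g_{\T_L}|\le C2^{-i/2}$ at all $j$ sources. These $j$ values of $g$ sum to one by \eqref{eq:harm}. The claim follows by letting $i\to\infty$.

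Subtracting the two statements of the claim, we get
\[
\Q(G\setminus G',\ \sigma_Tz_1\ne z_1)=\Q\big((1-1/j)\one_{G\setminus G'}\big)+o(1)\ge\tfrac12\Q(G\setminus G')+o(1).
\]
The left side tends to zero, since on that event some other $z_i$ is reached from $z_1$ within $2t_L'$ steps. Hence $\P(G\setminus G')\to0$.

Suppose now that the cycle of $z_1$ has length in $(t_L,t_L']$. Up to an event of vanishing probability, $G\setminus G'$ occurs provided that $\phi(\LL_r)\ge3/4$ and that $z_2,\dots,z_k$ meet every cycle of $\LL_r$. By Lemma \ref{lem:macro}, this proviso has probability close to one if we take $r$ small and then $k$ large.
\end{proof}

\section{Contacts and the Poisson--Dirichlet law}\label{sec:pd}
In this section we prove Theorem \ref{thm:general}. The \emph{contact measure} on $E\times E$ is
\[
\omega(e,f)=\frac{\one_{\{e^+=f^+\}}}{V\,n_{e^+}} .
\]
It is symmetric, has marginals $\nu$, and does not depend on $\pi$. When $e^+=f^+$, the map $\pi\mapsto\pi'=\pi\circ(e\,f)$ is an involution which changes probabilities by a factor of at most $\max(\theta,1/\theta)$.

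\subsection{Factorisation of the contact measure}
\begin{lemma}\label{lem:contact}
For each $\eta>0$ there is $\zeta>0$ such that, for large $L$, the following holds with probability at least $1-\eta$. If $X\subset E$ and $Y\subset\LL$ satisfy $|\partial X|,|\partial Y|\le h$, $\phi(X)\ge\beta$ and $\nu(Y)\ge\eta$, then $\omega(X\times Y)\ge\zeta$.
\end{lemma}
\begin{proof}
We may assume that all such $X$ are $\alpha$-spread. Call $x$ exceptional if $Q_k(x)$ is not sheltered for $X$, or if more than $n$ links have their head in $Q_k(x)^+$. By \eqref{eq:ui} and Markov's inequality, we can choose $k$ and then $n$ with the following property. With probability at least $1-\eta/2$, for all $X$ at once, the links with an exceptional head have $\nu$-mass at most $\eta/2$.

Let $e\in Y$ have a head which is not exceptional. The links $e,\pi e,\dots,\pi^ne$ are distinct, so their heads leave $Q_k(e^+)^+$. By Lemma \ref{lem:cross}, one of them enters a vertex $x$ of the core of $X$ with $n_x\le n$. This link is in $Y$, except for $O(h)$ choices of $e$. A vertex of the core is incident to a link of $X$. It is therefore the head of a link of $X$, except for at most $h$ vertices. Hence $\omega(X\times Y)\ge\eta/(2n(n+1))-O(h/V)$.
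\end{proof}

The next lemma says that certain functions have the same mean on all long arcs. The idea is that the mean just after a link agrees with the mean just before it, while rerouting at a contact joins the past of one link to the future of the other.

\begin{lemma}\label{lem:avg}
Consider one of the following two choices of a set $F$ and a function $\Phi:E\to[0,1]$.
\begin{enumerate}[(1)]
\item $F=\emptyset$, and $\Phi$ is the indicator of the marked links.
\item $F=\{\pi^iz:0\le i<s_0V\}$, where $z$ is a uniform link and $0<s_0\le1/4$ is fixed, and $\Phi(e)$ is the proportion of the links entering $e^+$ which lie in $F$.
\end{enumerate}
Then $\displaystyle\min_{c\in[0,1]}\ \max_{\text{arcs }F'\subset\LL\setminus F}\Big|\int_{F'}(\Phi-c)\,d\nu\Big|\to0$ in probability.
\end{lemma}
\begin{proof}
It suffices to show that every subsequence has a further subsequence along which this holds. Put
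\[
\Phi_s^+(e)=\frac1{sV}\sum_{1\le i\le sV}\Phi(\pi^ie),\qquad\Phi_s^-(e)=\frac1{sV}\sum_{0\le i<sV}\Phi(\pi^{-i}e).
\]
Composition with $\pi$ is unitary on $\ell^2(\nu)$. Take the expected spectral measure of $\Phi$, writing the eigenvalues as $e^{\mathrm it/V}$ with $t/V$ the principal argument. These measures have bounded mass, so along a subsequence they converge on $[-\infty,\infty]$. The multipliers of the two averages are bounded by $\min(1,C/(s|t|))$. They converge, locally uniformly in $t$, to $(e^{\pm\mathrm ist}-1)/(\pm\mathrm ist)$. This limit vanishes at infinity and tends to one on $\R$ as $s\to0$. By dominated convergence, for any choice of signs,
\begin{equation}\label{eq:lebesgue}
\lim_{r,s\to0}\ \limsup_{L\to\infty}\ \E\int|\Phi_s^\pm-\Phi_r^\pm|\,d\nu=0 .
\end{equation}

We next show that
\begin{equation}\label{eq:agree}
\lim_{s\to0}\ \limsup_{L\to\infty}\ \E\int_{(\LL\setminus F)^2}|\Phi_s^+(e)-\Phi_s^+(f)|\,d\omega(e,f)=0 .
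\end{equation}
Let $r<s$. Suppose first that $e\ne f$, and that both arcs issued from $T=\{e,f\}$ have length at least $rV$. Since $e,f\notin F$, the set $F$ and the function $\Phi$ are the same for $\pi$ and $\pi'$. Moreover $\Phi_r^-(e;\pi')=\Phi_r^-(e;\pi)$ and $\Phi_r^+(e;\pi')=\Phi_r^+(f;\pi)$. Thus
\[
|\Phi_r^+(e;\pi)-\Phi_r^+(f;\pi)|\le|\Phi_r^+-\Phi_r^-|(e;\pi)+|\Phi_r^+-\Phi_r^-|(e;\pi').
\]
So these pairs contribute at most $\E\int\big(2|\Phi_s^+-\Phi_r^+|+C|\Phi_r^+-\Phi_r^-|\big)d\nu$ to \eqref{eq:agree}. For every other pair, either one link is in $\LL\setminus\LL_r$, or the two links are within $rV$ steps of each other on a cycle. In the latter case the integrand is at most $r/s$. Now let $L\to\infty$, then $r\to0$, then $s\to0$. Lemma \ref{lem:meso} and \eqref{eq:lebesgue} give \eqref{eq:agree}.

Fix $\eta>0$ and take $\zeta$ from Lemma \ref{lem:contact}. Choose $s\le\eta$ so small that, for large $L$, the following hold with probability at least $1-\eta$: the integral in \eqref{eq:agree} is less than $\eta\zeta$, $\phi(\LL_s)\ge3/4$, and $\nu(\LL\setminus\LL_s)\le\eta$.

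Cut $\LL_s\setminus F$ into a tight number of arcs of length at most $\eta sV$. On each of them replace $\Phi_s^+$ by one of its values. This gives a function $\tilde\Phi$ within $\eta$ of $\Phi_s^+$. Let $c$ be a median of $\tilde\Phi$ with respect to $\phi$. Then $X=\{\tilde\Phi\le c\}$ has $\phi(X)\ge1/4\ge\beta$. If $Y=\{\tilde\Phi\ge c+3\eta\}$ had $\nu(Y)\ge\eta$, then on the event of Lemma \ref{lem:contact} the integral would be at least $\eta\zeta$. The same applies to $\{\tilde\Phi\le c-3\eta\}$.

Hence, with probability at least $1-2\eta-o(1)$, we have $|\Phi_s^+-c|\le4\eta$ on $\LL\setminus F$ outside a set of mass $3\eta$. Finally, $|\int_{F'}(\Phi-\Phi_s^+)d\nu|\le2s$ for every arc $F'$. Since $\nu(E)$ is tight, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:factor}
There is $\xi=\xi(\pi)\in[0,3]$, with $1/\xi$ tight as $L\to\infty$, such that
\[
\Delta(\pi):=\max_{\text{disjoint arcs }F,F'\subset\LL}\big|\omega(F\times F')-\xi\,\nu(F)\nu(F')\big|\to0\quad\text{in probability}.
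\]
\end{proposition}
\begin{proof}
We use case (2) of Lemma \ref{lem:avg} with $s_0=s$, in which $\int_{F'}\Phi\,d\nu=\omega(F\times F')$. Let $D(z)$ be the quantity which tends to zero there. Shifting $z$ by $i$ steps changes $F$ by at most $2i$ links. An arc minus the shifted set consists of at most two arcs. So $D(z)\le2D(\pi^iz)+Ci/V$. Since $\nu(E)$ is tight, it follows that $\max_{z\in\LL_s}D(z)\to0$ in probability.

In each cycle choose as many consecutive arcs of length $sV$ as possible, and call them the cells $F_1,F_2,\dots$. Uniformly in $i\ne j$ we have $\omega(F_i\times F_j)=c_is+o(1)$ in probability, for some numbers $c_i$. By symmetry of $\omega$, all these values equal $\xi_ss^2+o(1)$ for a single number $\xi_s$. By Lemma \ref{lem:meso}, the cells cover $\LL$ up to a mass which tends to zero in probability as $L\to\infty$ and then $s\to0$. When they have total mass at least $1/2$ and $s$ is small, the bound $\sum_j\omega(F_i\times F_j)\le s$ allows us to take $\xi_s\le3$. Every arc contains a union of cells which covers it up to mass $3s$. So $\Delta\to0$ in probability if $\xi\in[0,3]$ is chosen to minimise it.

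By Lemma \ref{lem:macro}, with probability close to one $\LL$ contains two disjoint unions of boundedly many arcs, each with $\phi\ge1/4$. Lemma \ref{lem:contact}, applied to these two sets, shows that $1/\xi$ is tight.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}
Put $\varrho=\nu(\LL)=\Lambda_L/V$. Statement (i) follows from Lemma \ref{lem:macro}, since $\varrho\ge dM\phi(\LL)$.

For (ii), fix $k\ge2$ and a permutation $\varsigma$ of $\{1,\dots,k\}$. Let $p_\varsigma(\pi)$ be the probability, given $\pi$, that $k$ independent uniform links of $\LL$ are distinct and that $\pi$ induces $\varsigma$ on them. Let $W_r(\varsigma)\subset E^k$ be the set of tuples of distinct links on which $\pi$ induces $\varsigma$, and for which all $k$ issued arcs have length at least $rV$. Put
\[
I_r(\varsigma)=(\omega\otimes\nu^{\otimes(k-2)})(W_r(\varsigma)),\qquad J_r(\varsigma)=\nu^{\otimes k}(W_r(\varsigma)).
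\]
By Lemma \ref{lem:meso}, $J_r(\varsigma)-\varrho^kp_\varsigma\to0$ in probability as $L\to\infty$ and then $r\to0$.

For fixed $r$ we claim that $I_r(\varsigma)-\xi J_r(\varsigma)\to0$ in probability. Fix the last $k-2$ links, and use the cells of the previous proof with $s$ much smaller than $r$. The indicator of $W_r(\varsigma)$ vanishes on $F_i\times F_i$. It is constant on $F_i\times F_j$, unless one of the two cells contains a link which is $0$ or $rV$ steps from a fixed link, or the two cells contain links $rV$ steps apart. The exceptional products have $\nu\otimes\nu$-mass $O(s\varrho)$. By Proposition \ref{prop:factor} their $\omega$-mass is $O(s\varrho)+o(1)$. The claim follows from that proposition by letting $s\to0$.

Let $\chi$ be a continuous function with compact support in $(0,\infty)^2$, and put $f=\chi(\xi,\varrho)/(\xi\varrho^k)$. Consider a tuple in $W_r(\varsigma)$ whose first two links have the same head, and reroute at these links. For $\pi'$ the tuple lies in $W_r(\varsigma')$, where $\varsigma'=\varsigma\circ(1\,2)$. For large $L$ we have $\varrho(\pi')=\varrho(\pi)$. The two routings have two disjoint arcs of length at least $rV$ in common, so
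\[
|\xi(\pi')-\xi(\pi)|\le(\Delta(\pi)+\Delta(\pi'))/r^2 .
\]
Since $f$ is bounded and uniformly continuous, and vanishes for large $\varrho$, \eqref{eq:reroute} gives
\[
\theta^{-\cyc(\varsigma)}\,\E[fI_r(\varsigma)]=\theta^{-\cyc(\varsigma')}\,\E[fI_r(\varsigma')]+o(1).
\]
Let $L\to\infty$, then $r\to0$, and then $\chi\uparrow1$. The variables $\xi$, $\varrho$ and their inverses are tight, so
\[
\theta^{-\cyc(\varsigma)}\,\E p_\varsigma-\theta^{-\cyc(\varsigma')}\,\E p_{\varsigma'}\to0 .
\]

The function $p_\varsigma$ is invariant under conjugation of $\varsigma$, so this relation holds with any transposition in place of $(1\,2)$. Also $\sum_\varsigma\E p_\varsigma\to1$. Hence $\E p_\varsigma$ converges to the Ewens law, for every $k$. By Kingman's theorem \cite[Chapters 2 and 3]{Pitman}, a sequence of random ranked mass partitions converges in law if the partitions induced on all finite samples do, and the Ewens partitions correspond to $\PD(\theta)$. This proves (ii).

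For (iii), case (1) of Lemma \ref{lem:avg} and Lemma \ref{lem:meso} give
\[
\phi(\ell^{(1)})=\phi(\LL)\,|\ell^{(1)}|/\Lambda_L+o(1)\quad\text{in probability}.
\]
By (ii), Lemma \ref{lem:macro} and the choice of $\beta$, we have $\phi(\ell^{(1)})\ge\beta$ with probability at least $1-\varepsilon/4-o(1)$. By Proposition \ref{prop:spread} the cycle $\ell^{(1)}$ is then $\alpha$-spread w.h.p. It visits its whole core, which has at least $(1-\varepsilon/4)V$ vertices. By translation invariance it visits each given vertex with probability at least $1-\varepsilon/2-o(1)$. This proves (iii).\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Let $M$ be given by Theorem \ref{thm:general}. We show that the networks of Lemma \ref{lem:equiv} are $M$-dense. They are clearly translation invariant.

We need two bounds on the sum $Z(m)$ in \eqref{eq:mu}. Form the pairs at the vertices one at a time. At each step at most one choice closes a loop. Hence
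\begin{equation}\label{eq:Z1}
\prod_x(2n_x-1)!!\le Z(m)\le\prod_xN(N+2)\cdots(N+2n_x-2)\qquad\text{if }N\ge1 .
\end{equation}
Next, let $m'$ be obtained from $m$ by adding two links on $\{x,y\}$. Each pairing of $m'$ arises in a unique way from a pairing of $m$ as follows. At each of $x$ and $y$, we either pair the two new links with each other or insert them into an old pair. This changes the number of loops by at most one. So, for all $N>0$,
\begin{equation}\label{eq:Z2}
\min(N,1/N)\le\frac{Z(m')}{Z(m)(2n_x+1)(2n_y+1)}\le\max(N,1/N).
\end{equation}

\paragraph{Uniform integrability.}
In all four cases $v$ is tempered and $U$ is good. Thus $\Vcal(n)\ge\bar v\sum_xn_x^2$ and $\bar U(n)(2n-1)!!\le C^{n+1}$. It follows that $\mu(m)\le C^V\prod_fC^{m_f}/m_f!$. The total mass of $\mu$ is at least $C^{-V}$: use the empty configuration, or in case (a) a configuration with $n\equiv1$. Hence $\E\prod_f\sqrt{m_f!}\le C^V$. By Jensen's inequality and translation invariance, $\E\log(m_f!)\le C$ for every edge $f$. So $n_o$ is uniformly integrable. It remains to prove \eqref{eq:dense}.

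\paragraph{Case (a).}
The \emph{pattern} at $x$ is the vector $\boldsymbol k\in\N_0^{2d}$ of the link numbers on its edges. Let $m^{\boldsymbol k}$ be the configuration obtained from one such pattern by repeated reflections in planes bisecting edges. Put $z(\boldsymbol k)=\P(m=m^{\boldsymbol k})^{1/V}$. For integer $N\ge1$, even $L$, and tempered and separable $v$, the chessboard estimate \cite[Theorem 4.2, Proposition 4.3 and Remark 4.4]{QT} states that
\[
\P(\text{the pattern at $x$ is $\boldsymbol k_x$ for all }x\in Y)\le\prod_{x\in Y}z(\boldsymbol k_x).
\]
This is our only use of reflection positivity. It suffices to show that the sum of $z(\boldsymbol k)$ over the patterns with an entry less than $2M$ is at most $1/M$.

In $m^{\boldsymbol k}$ all local times equal $n=\frac12\sum_ik_i$. If $U(n)=0$, then $z(\boldsymbol k)=0$. Otherwise, let $\boldsymbol k'$ maximise the multinomial coefficient $\binom{2n}{\boldsymbol k'}$, so that $\binom{2n}{\boldsymbol k'}\ge(2d)^{2n}/(2n+1)^{2d}$. A pattern with an entry less than $2M$ has $\binom{2n}{\boldsymbol k}\le(2n+1)^{2M}(2d-1)^{2n}$. By \eqref{eq:mu} and \eqref{eq:Z1},
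\[
z(\boldsymbol k)\le\Big(\frac{\mu(m^{\boldsymbol k})}{\mu(m^{\boldsymbol k'})}\Big)^{1/V}\le C(n+1)^C\Big(1-\frac1{2d}\Big)^n,\qquad C=C(d,N,M).
\]
So the patterns with $n\ge R_0$ contribute at most $1/(2M)$, if $R_0=R_0(d,N,M)$ is large.

Since $U$ is good and has range at least $R_0$, we have $U(R_0)>0$. For $n<R_0$, comparison with a pattern of local time $R_0$ gives $z(\boldsymbol k)\le C\lambda^{n-R_0}$, where $C$ does not depend on $\lambda$ or $L$. These finitely many patterns contribute at most $1/(2M)$ when $\lambda$ is large.

\paragraph{Cases (b)--(d).}
We find constants $r$ and $J$ such that, for any given $\Gamma>1$, the following holds under a suitable choice of $\lambda_0$, $\gamma_0$ or $R_0$.

\emph{If $\mu(m)>0$ and $x$ is thin, then $\mu(m)$ can be multiplied by at least $\Gamma$ by changing $m$ within sup-distance $r$ of $x$. The change belongs to a list of $J$ possibilities which does not depend on $m$.}

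This implies \eqref{eq:dense}. Indeed, choose $Y'\subset Y$ with mutual distances greater than $2r+2$ and $|Y'|\ge|Y|/(4r+5)^d$. Apply the changes at the points of $Y'$ one after another. The resulting map is at most $J^{|Y'|}$-to-one. So the probability in \eqref{eq:dense} is at most $(J/\Gamma)^{|Y'|}$, and it remains to take $\Gamma$ large.

In case (b), $U(n+1)/U(n)=1/(N+2n)$. By \eqref{eq:Z2}, adding two links to an edge at $x$ which is not thick multiplies $\mu$ by at least $c\lambda^2/(2M+1)^2$. This exceeds $\Gamma$ for large $\lambda$.

In case (c), choose $r_0$ such that the cube $[-r_0,r_0]^d$ contains the support of $u$, and such that its adjacency matrix $\mathsf A$ has an eigenvalue greater than $1/\lambda$. This is possible because $2d\lambda>1$. Let $B_i$ be the cube of radius $ir_0$ around $x$, let $r=3r_0+1$, and assume $\gamma\le1$. We distinguish three situations.

\emph{1. Some $y\in B_3$ has $n_y\ge\Gamma_1/\gamma$.} Remove two links from an edge $\{y,z\}$ which carries at least $n_y/d$ links. Since $u\ge0$, this decreases $\Vcal$ by at least $\gamma u(o)n_z$. By \eqref{eq:Z2}, $\mu$ is multiplied by at least
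\[
c\,\frac{n_y}{n_z}\,e^{\gamma u(o)n_z}\ge c\gamma n_y\ge c\Gamma_1 .
\]
We choose $\Gamma_1$ such that this is at least $\Gamma$.

\emph{2. Situation 1 does not occur, and some edge $f=\{y,z\}$ in $B_2$ has $(n_y+1)(n_z+1)\ge\Gamma_2(m_f+2)^2$.} Add two links to $f$. This increases $\Vcal$ by at most $C\Gamma_1$, so $\mu$ is multiplied by at least $c\Gamma_2e^{-C\Gamma_1}$. We choose $\Gamma_2$ such that this is at least $\Gamma$.

\emph{3. Neither situation occurs.} Since $x$ is thin, $n_x+1\le\Gamma_2(2M+2)^2$. For an edge $f=\{y,z\}$ in $B_2$ we have $m_f\le2n_z$, and hence $n_y+1\le4\Gamma_2(n_z+1)$. So the local times in $B_2$ are bounded by a constant $n^*$ which does not depend on $\gamma$.

Let $\mu_0$ be the weight \eqref{eq:mu} with $U\equiv1$ and $v=0$. The configurations in $B_1$ with $t$ links have total $\mu_0$-weight at least $\theta\lambda^t\operatorname{Tr}(\mathsf A^t)/t$, which is the contribution of single loops. Their number is polynomial in $t$. So for large even $t$ one of them, $m^\circ$, has $\mu_0(m^\circ)\ge e^{ct}$. Since $Z(m+m^\circ)\ge Z(m)Z(m^\circ)$,
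\[
\frac{\mu(m+m^\circ)}{\mu(m)}\ge e^{ct}\prod_f\binom{m_f+m_f^\circ}{m_f}^{-1}e^{-C\gamma t(t+n^*)} .
\]
The product of the binomial coefficients is bounded by a polynomial in $t$, because $m_f\le2n^*$ in $B_1$. Taking $t$ large and then $\gamma$ small makes the ratio at least $\Gamma$.

In case (d) we omit situation 1. In situation 2, whenever an endpoint of $f$ has local time $R$, we first remove two links from an edge at this endpoint which carries at least $R/d$ links. All local times are at most $R$, so by \eqref{eq:Z2} this multiplies $\mu$ by at least a constant independent of $R$. We then add two links to $f$, and the total factor is at least $c\Gamma_2$. Situation 3 is unchanged, provided that $R\ge n^*+t$.

In each case the number of possible changes depends only on $d$ and $r$. This proves \eqref{eq:dense}, and Theorem \ref{thm:main} follows from Theorem \ref{thm:general} and Lemma \ref{lem:equiv}.\qed

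\end{document}
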